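\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\BV}{\mathbb V}
\newcommand{\Eb}{\overline{\mathcal E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sq}{\mathsf q}
\newcommand{\se}{\mathsf e}
\newcommand{\sd}{\mathsf d}
\newcommand{\Lt}{\otimes^{\mathbb L}}
\newcommand{\U}{\mathrm U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\rig}{\mathrm{rig}}
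\newcommand{\red}{\mathrm{red}}
\newcommand{\del}{\operatorname{\partial Orb}}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsection}

\title[AFL with level on the odd factor]{Arithmetic Fundamental Lemma with arbitrary level on the odd unitary group}
\author{Claude}
\date{Autonomous unpublished manuscript}

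\begin{document}

\begin{abstract}
We prove the Arithmetic Fundamental Lemma identity for $\U(n)\times\U(n+1)$, with no correction term, for all test functions which are spherical on the factor of even rank. The other factor and the length of the special vector are arbitrary. The intersection number does not depend on integral models, and the identity holds for every transfer which is spherical on the even factor. The conjecture of Li, Rapoport and Zhang for the spherical Hecke algebra is a special case.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime and let $F/F_0$ be an unramified quadratic extension of $p$-adic fields. The arithmetic fundamental lemma (AFL) of W.~Zhang \cite{Zha12} computes the intersection number of the diagonal cycle $\Delta\subset\CN_n\times\CN_{n+1}$ in a product of unitary Rapoport--Zink spaces (RZ spaces) with a translate $g\Delta$. It was proved in \cite{Zha21,MZ,ZZha}. Li, Rapoport and Zhang \cite{LRZ} attached an operator $\mathbb T_\varphi$ to each spherical Hecke function $\varphi$ and conjectured that
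\begin{equation}\label{eq:LRZ}
2\langle g\Delta,\mathbb T_\varphi\Delta\rangle\cdot\log q=-\omega(\gamma)\del(\gamma,\varphi')
\end{equation}
whenever $\varphi$ is the base change of a spherical function $\varphi'$ on $G'=\GL_n(F)\times\GL_{n+1}(F)$. They proved this for $n=1$. E.~Chen \cite{Chen} proved a semi-Lie variant in dimension two, and Howard \cite{How26} treated a two-dimensional case of an analogue for Kudla--Rapoport cycles.

In the presence of level structure one expects in general only an \emph{arithmetic transfer} (AT) statement, cf.\ \cite{RSZ1,RSZ2,LRZ2}. The left side then depends on a regular model, and the right side on the choice of a transfer. Hence an AT statement asserts the identity for \emph{some} transfer, or up to an unspecified correction term. Explicit transfers have been found for certain characteristic functions, cf.\ \cite{ZZha,LRZ2}. We show that both ambiguities disappear as soon as one of the two factors, the one of even rank, is spherical.

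Let $n\ge1$, and let $m$ be the even number among $n$ and $n+1$. Fix any $c_0\in F_0^\times$. For $i=0,1$, let $W_i=W_i^\flat\oplus Fe$ be an orthogonal sum with $(e,e)=c_0$, where $W_0^\flat,W_1^\flat$ are the two hermitian spaces of dimension $n$. We number them so that the $m$-dimensional member $V$ of the pair $(W_0^\flat,W_0)$ is split. The $m$-dimensional member $\BV$ of $(W_1^\flat,W_1)$ is then non-split. Put $G_i=\U(W_i^\flat)\times\U(W_i)$.

We call $\varphi\in C_c^\infty(G_0)$ \emph{half-spherical} if it is right invariant under the stabilizer $K\subset\U(V)$ of some self-dual lattice. This lattice may be in any position relative to $e$. We call $\varphi'\in C_c^\infty(G')$ half-spherical if it is right invariant under $\GL_m(O_F)$. For half-spherical $\varphi$ we define an intersection number $\Int(g,\varphi)$ which uses only the generic fiber of the RZ tower of the odd factor. It agrees with the usual K-theoretic intersection number on regular models (Proposition \ref{prop:models}).

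\begin{theorem}\label{thm:main}
Let $n\geq 1$, and let $\varphi\in C_c^\infty(G_0)$ be half-spherical.
\begin{enumerate}
\item[(i)] The pair $(\varphi,0)$ has a half-spherical transfer $\varphi'\in C_c^\infty(G')$.
\item[(ii)] For every such $\varphi'$, and all matching regular semi-simple $\gamma\in G'$ and $g\in G_1$,
\[
2\Int(g,\varphi)\cdot\log q=-\omega(\gamma)\del(\gamma,\varphi').
\]
\end{enumerate}
\end{theorem}

Thus the component of $\varphi$ on the odd factor may lie in the Iwahori Hecke algebra, or have any depth. For transfers which are not half-spherical, Corollary \ref{cor:any} determines the correction term. For odd $n$, the theorem shows that the AT identity of type $(r,0)$ in \cite{LRZ2} holds for every half-spherical transfer. When $c_0$ is a unit and both factors are spherical, we obtain the following.

\begin{corollary}\label{cor:LRZ}
The formula \eqref{eq:LRZ} holds for all $n$. Here the atomic operators of \cite{LRZ} which make up $\mathbb T_\varphi$ may be composed in any order.
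\end{corollary}

Let us describe the proof. Half-spherical functions give rise to a space $\CA$ of functions of two self-dual lattices and a vector $u\in V$. The Weil representation and the quasi-reflections in $u$ act on $\CA$. We show that $\CA$ is generated under these operators by elements coming from the spherical Hecke algebra, and that both sides of the AFL transform in the same way. For the Fourier transform this rests on a formula for the multiplicity of a special divisor at a CM point of arbitrary conductor. On a generator, the difference of the two sides has so many symmetries that it must vanish. The AFL for the unit element and Leslie's fundamental lemma \cite{Les} are inputs to the proof.

Several ideas are borrowed. The use of the Fourier transform together with an uncertainty principle comes from \cite{BP,Zha21,LZ}. Its combination with rank one perturbations comes from \cite{AGRS}. Step 1 of \S\ref{ss:genproof} is a case of Howe's lattice model argument \cite[Ch.~5]{MVW}, and the functions in \S\ref{ss:triples} are related to the mirabolic Hall bimodule \cite{FGT}. Our multiplicity formula extends results of Gross \cite{Gr} and Howard \cite{How12}, and its proof uses an analogue of Artin's formal Brauer group \cite{Art}. Removing level structure by enlarging the lattice is a device used in \cite{HM}. The coordinates in \S\ref{ss:level} are the relative Cayley map of \cite{ZZha}.

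We prove nothing about functions which are not spherical on the even factor. Nor do we prove the commutativity conjecture of \cite{LRZ}; we only obtain its consequence for intersection numbers.

In \S3 we study orbital integrals. In \S4 we determine generators of $\CA$. In \S5 we define the intersection numbers. In \S6 we reduce Theorem \ref{thm:main} to a semi-Lie version. In \S7 we compute the Fourier transform of the intersection numbers, and in \S8 we finish the proof. The appendix contains a lemma on intersections in formal schemes.

\section{Notations}

We write $\varpi$ for a uniformizer of $F_0$, $q$ for the cardinality of its residue field, $v$ for the valuation, and $\eta=(-1)^v$. Fix $\delta\in O_F^\times$ with $\bar\delta=-\delta$. Let $C$ be a completed algebraic closure of $\breve F$, with residue field $\bar k$. Algebraic groups over $F_0$ are identified with their groups of points.

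Hermitian forms are linear in the first variable. A hermitian space is \emph{split} if it contains a self-dual lattice. Fix an additive character $\psi$ of $F_0$ of conductor $O_{F_0}$, and let $\psi_F=\psi\circ\mathrm{Tr}_{F/F_0}$. The Fourier transform on a quadratic space is taken with respect to $\psi$, the associated bilinear form, and the self-dual measure. On a hermitian space the quadratic form is $\sq(u)=(u,u)$. We put $x^+=\max(x,0)$.

\section{Orbital integrals}

\subsection{Half-spherical functions}\label{ss:half}

We use matching and transfer as in \cite[\S3]{LRZ}. Let $H_i=\U(W_i^\flat)\subset G_i$, $H_1'=\GL_n(F)$ and $H_2'=\GL_n(F_0)\times\GL_{n+1}(F_0)$. Then
\[
\Orb(\gamma,\varphi',s)=\int_{H_1'\times H_2'}\varphi'(h_1^{-1}\gamma h_2)\,|\det h_1|_F^s\,\eta(h_2)\,dh_1\,dh_2,
\]
where $\eta(h_2)$ is $\eta\circ\det$ of the component of size $m$. Its value and derivative at $s=0$ are $\Orb(\gamma,\varphi')$ and $\del(\gamma,\varphi')$. For $\gamma=(\gamma_1,\gamma_2)$, put $\gamma_0=\gamma_1^{-1}\gamma_2$ and $s_\gamma=\gamma_0\bar\gamma_0^{-1}$. With $e$ the last basis vector, the transfer factor is
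\[
\omega(\gamma)=\eta(\det\gamma_0)^n\,\eta\big(\det(e,s_\gamma e,\dots,s_\gamma^ne)\big).
\]
Let $G'_{\rs,1}$ be the set of regular semi-simple elements which match an element of $G_1$.

For $\varphi'\in C_c^\infty(G')$, the function $\varphi'^\natural(\gamma)=\int_{H_2'}\varphi'(\gamma h)\eta(h)\,dh$ lies in $\mathscr H=L^2(G'/H_2',\eta)$. The vectors $\varphi'^\natural$ with $\varphi'$ half-spherical form a $G'$-stable subspace. Let $\pr$ be the orthogonal projection onto its closure $\mathscr H_0$. For smooth vectors $\phi_1,\phi_2\in\mathscr H$ and $s\in i\mathbb R$, put
\[
[\phi_1,\phi_2]_s=\int_{H_1'}\langle h\phi_1,\phi_2\rangle\,|\det h|_F^s\,dh .
\]
The representation $\mathscr H$ is tempered, cf.\ \cite[\S1.7]{BPG}, \cite{BPP}. So its smooth matrix coefficients are bounded by Harish-Chandra's function $\Xi$, uniformly on vectors of fixed level \cite{CHH}. The function $\Xi$ is integrable over $H_1'$, even with logarithmic weights \cite{Har}. Hence $[\,,\,]_s$ converges, is smooth in $s$, and is continuous on vectors of fixed level. Unfolding gives
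\begin{equation}\label{eq:unfold}
[\varphi_1'^\natural,\varphi_2'^\natural]_s=\int_{G'}\Orb(\gamma,\varphi_1',s)\overline{\varphi_2'(\gamma)}\,d\gamma
=\int_{H_1'\backslash G'_\rs/H_2'}\Orb(\gamma,\varphi_1',s)\overline{\Orb(\gamma,\varphi_2',s)}\,d\gamma .
\end{equation}
In particular $[\,,\,]_s$ is positive semi-definite.

\begin{proposition}\label{prop:unique}
Let $\varphi'$ be half-spherical.
\begin{enumerate}
\item[(i)] $\Orb(\cdot,\varphi')$ vanishes on $G'_{\rs,1}$.
\item[(ii)] If $\phi\in\mathscr H_0$ is smooth and $[\phi,\phi]_0=0$, then $[\phi,\varphi_2'^\natural]_s=O(s^2)$ for all $\varphi_2'\in C_c^\infty(G'_{\rs,1})$. In particular, if $\Orb(\cdot,\varphi')=0$, then $\del(\cdot,\varphi')$ vanishes on $G'_{\rs,1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \cite[Cor.~4.5.1]{BeP}, the function $\varphi'$ matches $0\in C_c^\infty(G_1)$ if the relative character $I_{\mathrm{BC}(\pi)}(\varphi')$ vanishes for all tempered $H_1$-distinguished representations $\pi$ of $G_1$. An unramified parameter is not relevant for the non-quasi-split group $\U(\BV)$. Hence $\mathrm{BC}(\pi)$ has no $\GL_m(O_F)$-fixed vector, and $\varphi'$ acts on it by zero.

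(ii) Put $\phi_2=\pr\varphi_2'^\natural$. By (i) and continuity, $[\cdot,\varphi_2'^\natural]_0$ vanishes on the smooth vectors of $\mathscr H_0$. So $[\phi_2,\phi_2]_0=[\phi_2,\varphi_2'^\natural]_0=0$. The smooth non-negative functions $[\phi,\phi]_s$ and $[\phi_2,\phi_2]_s$ vanish at $0$, hence are $O(s^2)$. Now apply the Cauchy--Schwarz inequality to $[\phi,\varphi_2'^\natural]_s=[\phi,\phi_2]_s$. The last assertion follows from \eqref{eq:unfold}.
\end{proof}

\subsection{The semi-Lie setting}\label{ss:semi}

Let $\CA$ be the space of locally constant $\U(V)$-invariant functions $\Phi(\Lambda,\Lambda',u)$ with compact support modulo $\U(V)$, where $\Lambda,\Lambda'$ are self-dual lattices in $V$ and $u\in V$. On the linear side, let
\[
\CX'=\{(\gamma,u_1,u_2)\in\GL_m(F)\times F^m\times(F^m)^*\mid\gamma\bar\gamma=1,\ \gamma\bar u_1=u_1,\ \bar u_2=u_2\gamma\}.
\]
The group $\GL_m(F)$ acts by $(h\gamma\bar h^{-1},hu_1,u_2h^{-1})$. The fiber of $\CX'$ over $\gamma$ is a split quadratic space for $\sq=u_2u_1$. Let $\CA'=C_c^\infty(\CX')^{\GL_m(O_F)}$.

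To $(g,u)$ in $\U(V)\times V$ or $\U(\BV)\times\BV$ we attach the polynomials
\[
P(T)=\det(T-g),\qquad R(T)=P(T)\,\big(g(T-g)^{-1}u,u\big).
\]
The same formulas, with $u_2\gamma(T-\gamma)^{-1}u_1$, apply to $\CX'$. An element is regular semi-simple if $P$ and $R$ are coprime. The invariants $(P,R)$ identify the set $\CB$ of regular semi-simple $\GL_m(F_0)$-orbits in $\CX'$ with $\CB_0\sqcup\CB_1$, where $\CB_0$, resp.\ $\CB_1$, is the set of regular semi-simple orbits for $V$, resp.\ $\BV$, cf.\ \cite{Zha21}.

For regular semi-simple $x\in\CX'$, put $\ell(x)=v(\det(u_1,\gamma u_1,\dots,\gamma^{m-1}u_1))$. For $\Phi\in\CA$ and $\Psi\in\CA'$, define
\begin{gather*}
O_\Phi(g,u)=\sum_\Lambda\Phi(\Lambda,g\Lambda,u),\qquad O_\Psi(x)=\sum_h(-1)^{\ell(h^{-1}x)}\Psi(h^{-1}x),\\
I_\Psi(x)=-\sum_h(-1)^{\ell(h^{-1}x)}\ell(h^{-1}x)\Psi(h^{-1}x),
\end{gather*}
where $h$ runs through $\GL_m(F_0)/\GL_m(O_{F_0})$. These functions are locally constant. We consider $O_\Phi$ on $\CB_0$ and $I_\Psi$ on $\CB_1$, and extend both by zero to $\CB$.

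For $t\in F_0$, put $\beta=t\delta+\sq(u)/2$. When $\beta\ne0$, we have the unitary quasi-reflection
\[
r_{u,t}(y)=y-\beta^{-1}(y,u)u,\qquad r_{u,t}^{-1}=r_{u,-t}.
\]
The following operators act on $\CA$ and on $\CA'$.
\begin{enumerate}
\item[(a)] Multiplication by a locally constant function of $\sq$.
\item[(b)] Dilation of the vector variables by $\varpi^{\pm1}$.
\item[(c)] For $t\in F_0^\times$, the operator $\tau_t\Phi(\Lambda,\Lambda',u)=\Phi(\Lambda,r_{u,t}\Lambda',u)$, resp.
\[
\tau_t\Psi(\gamma,u_1,u_2)=\Psi\big((1-\beta^{-1}u_1u_2)\gamma,\ \delta\beta^{-1}u_1,\ \delta^{-1}\beta u_2\big).
\]
\item[(d)] The Fourier transform in the vector variables, denoted by a hat.
\end{enumerate}
The substitution in (c) is a $\GL_m(F)$-equivariant homeomorphism of $\CX'$. Like $(g,u)\mapsto(r_{u,t}g,u)$, it induces on $\CB$ the map
\begin{equation}\label{eq:tau}
\tau_t(P,R)=(P+\beta^{-1}R,\ -\bar\beta\beta^{-1}R).
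\end{equation}
The substitutions (b) and (c) shift $\ell$ by a multiple of $m$ which depends only on the orbit. Since $m$ is even, we obtain the following.

\begin{lemma}\label{lem:abc}
Each of the operators \textup{(a)--(c)} acts on $O_\Phi$ and on $O_\Psi$ through one and the same multiplication or pullback of functions on $\CB$. The same holds for $I_\Psi$ if $O_\Psi$ vanishes on $\CB_1$.\qed
\end{lemma}

\subsection{The Fourier transform}\label{ss:rankone}

Fix a separable polynomial $P$ occurring in $\CB$. Let $E=F[T]/(P)$, with the semi-linear involution $T\mapsto T^{-1}$. Let $E^1$ be its group of elements of norm one, and $E_0=\prod k_i$ the fixed algebra. Let $v_i$ be the normalized valuation of the field $k_i$, and $f_i$ its residue degree over $F_0$. Then $E_i=k_i\otimes F$ is a field if and only if $f_i$ is odd; we then call $i$ \emph{inert}. Put $\ell=\sum f_iv_i$ on $E_0^\times$.

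Choose a linear form $\tr\colon E_0\to F_0$ for which $O_{E_0}$ is self-dual. The points of $\CB$ over $P$ are parametrized by $\xi\in E_0^\times$, through
\[
(au,u)=\tr(a\xi),\quad\text{resp.}\quad u_2au_1=\tr(a\xi),\qquad a\in E_0.
\]
The point $\xi$ lies in $\CB_0$ if and only if $\ell(\xi)$ is even. For $\phi\in C_c^\infty(E_0\times E_0)$, with $y=\xi/x$ and $\vol(O_{E_0}^\times)=1$, put
\[
O(\phi)(\xi)=\int\phi(x,y)(-1)^{\ell(x)}d^\times x,\qquad
J(\phi)(\xi)=\int\phi(x,y)(-1)^{\ell(x)}\frac{\ell(y)-\ell(x)}2\,d^\times x.
\]
Let $\CK_P$ be the space of all $O(\phi)$. We recall the transfer in rank one and its compatibility with the Fourier transform, cf.\ \cite[\S4]{Z14}.
\begin{itemize}
\item The Weil representation of $\SL_2(E_0)$ descends to a smooth representation on $\CK_P$. The unipotent element $n(a)$ acts by $\psi(\tr(a\xi))$, and the Weyl element by $wO(\phi)=O(\hat\phi)$.
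\item The parities of the $v_i(\xi)$, $i$ inert, decompose $\CK_P$ into subrepresentations. They are indexed by the hermitian $E$-modules $V_E$ of rank one. The summand for $V_E$ consists of the functions $\xi(u)\mapsto\int_{E^1}\zeta(au)\,da$ with $\zeta\in C_c^\infty(V_E)$. On it, $w$ is induced by $\zeta\mapsto\hat\zeta$ if $V_E$ is split over $F$, and by $\zeta\mapsto-\hat\zeta$ otherwise.
\end{itemize}

For inert $i$ and $Q=q^{f_i}$, define an operator in the $i$-th variable by
\begin{equation}\label{eq:L}
(\CL_iD)(\xi_i)=\sum_{l\not\equiv v_i(\xi_i)\bmod2}D_l\,Q^{-l}\big(Q^{\min(l,v_i(\xi_i))}-Q^{-1}\big)^+ ,
\end{equation}
where $D_l$ is the mean value of $D$ on $\{v_i=l\}$. Put $\CL=\sum_{i\text{ inert}}f_i\CL_i$. We call a linear map to $\CK_P$ \emph{equivariant} if it takes the Fourier transform to $w$.

\begin{lemma}\label{lem:J}
The map $\phi\mapsto J(\phi)-\CL O(\phi)$ has values in $\CK_P$ and is equivariant.
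\end{lemma}

\begin{proof}
By the Leibniz rule we may assume that $E_0$ is a field, with uniformizer $\pi$. We divide $J$ and $\CL$ by the residue degree. It suffices to treat $\phi$ which transforms under $(O_{E_0}^\times)^2$ by a character $(\chi,\chi)$, since the other isotypic parts contribute zero.

If $\chi$ is ramified, we may assume that $\phi$ is supported where $x$ and $y$ have valuations $a$ and $b$. Then $\CL O(\phi)=0$ and $J(\phi)=\frac{b-a}2O(\phi)$. The function $\hat\phi$ is of the same kind, with the same value of $b-a$.

If $\chi$ is trivial, we may take for $\phi$ the characteristic function $\phi_{a,b}$ of $\pi^aO_{E_0}\times\pi^bO_{E_0}$. We have $\hat\phi_{a,b}=Q^{-a-b}\phi_{-b,-a}$. In the non-inert case, $J(\phi)=\frac{b-a}2O(\phi)$ again. In the inert case, let $\se_j$ be the characteristic function of the set of $\xi$ with valuation in $j+2\mathbb Z_{\geq0}$, and put $\CL_0\se_j=\se_{j+1}+\se_{j+3}+\cdots$. Then
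\[
O(\phi_{a,b})=(-1)^a\se_{a+b},\qquad w\se_j=(-Q)^{-j}\se_{-j},\qquad J(\phi_{a,b})=\big(\tfrac{b-a}2+\CL_0\big)O(\phi_{a,b}).
\]
For $j\ge0$, summing the geometric series in \eqref{eq:L} gives
\[
(\CL-\CL_0)\se_j=\sum_i\epsilon_iQ^{i-j}\se_i,\qquad(\CL-\CL_0)\se_{-j}=-\sum_i\epsilon_i\se_{-i}.
\]
Here $0\le i<j$ and $i\not\equiv j\bmod 2$, with $\epsilon_0=Q/(Q+1)$ and $\epsilon_i=1$ for $i>0$. Hence $\CL-\CL_0$ commutes with $w$.
\end{proof}

\begin{proposition}\label{prop:FTan}
Over $P$, the maps $\Phi\mapsto O_\Phi$ and $\Psi\mapsto O_\Psi$ have values in $\CK_P$ and are equivariant. The same holds for $\Psi\mapsto I_\Psi-\CL O_\Psi$ on the space of $\Psi$ with $O_\Psi|_{\CB_1}=0$.
\end{proposition}

\begin{proof}
For fixed $g$, resp.\ $\gamma$, only finitely many orbits of lattices under the centralizer $E^1$, resp.\ $E_0^\times$, contribute. This gives the assertion for $O_\Phi$. Identify the fiber of $\CX'$ over $\gamma$ with $E_0\times E_0$. Along the $j$-th orbit of lattices, the weight $\ell$ is $\ell(x)+\ell_j$ for a constant $\ell_j$. So $O_\Psi=\sum_jO(\phi_j)$, where $\Psi\mapsto\phi_j$ commutes with the Fourier transform. On $\CB_1$,
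\[
I_\Psi=\sum_j\big(J(\phi_j)-\ell_jO(\phi_j)\big)-\tfrac12\ell(\xi)O_\Psi .
\]
The last term vanishes, and $\CL O_\Psi$ is supported on $\CB_1$. Now apply Lemma \ref{lem:J}.
\end{proof}

\subsection{A vanishing criterion}

\begin{lemma}\label{lem:unc}
Let $D\in\CK_P$ with $wD=D$. Suppose that $\tr(a\xi)\in O_{F_0}$ on the support of $D$, for some $a\in E_0\smallsetminus O_{E_0}$. Then $D=0$.
\end{lemma}

\begin{proof}
The stabilizer of $D$ is open and contains $n(a)w$, which has trace $\pm a$. Its projection to some $\SL_2(k_i)$ is therefore open and unbounded, hence surjective \cite{Pr}. Its intersection with $\SL_2(k_i)$ is then open and normal, hence equal to $\SL_2(k_i)$. A function on $E_0^\times$ fixed by $n(k_i)$ is zero.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $D$ be a function on $\CB$, supported in $\CB_1\cap\{\sq\in O_{F_0}\}$. Assume that
\begin{enumerate}
\item[(1)] the coefficients of $P$ are bounded on the support of $D$;
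\item[(2)] $D\circ\tau_t=D$ for all $t\in O_{F_0}^\times$;
\item[(3)] over each separable $P$, the function $D$ lies in $\CK_P$ and is fixed by $w$.
\end{enumerate}
Then $D$ vanishes over all separable $P$.
\end{proposition}

\begin{proof}
Suppose not. Among the points $(P,R)$ of the support with $P$ separable, call those \emph{extremal} for which the Gauss norm $\|P\|$ is maximal. Let $(P,R)$ be extremal and let $t$ be a unit. Then $\beta$ is a unit. Since $P$ and $R$ are coprime, $P+\beta^{-1}R$ is separable for almost all $t$. Hence $\|R\|\le\|P\|$. Moreover $\|P+\beta^{-1}R\|=\|P\|$ unless $t$ lies in one particular residue class. As $q\geq3$, the point $\tau_t(P,R)$ is extremal for some unit $t$.

For an irreducible polynomial $\mathfrak p\neq T$ over the residue field of $F$, let $\BV_{\mathfrak p}\subset\BV$ be the part on which the eigenvalues of $g$ reduce to roots of $\mathfrak p$. The parts for which $\mathfrak p$ is not self-dual, and the parts with non-unit eigenvalues, pair off hyperbolically. So $\BV_{\mathfrak p}$ is non-split for some self-dual $\mathfrak p$. We may therefore fix $\mathfrak p$ such that the set $\Sigma$ of extremal points with $\BV_{\mathfrak p}$ non-split is non-empty.

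Multiply $P$ and $R$ by the power of $\varpi$ that makes $P$ primitive. The length of $O_F[T]/(P,R)$ at $\mathfrak p$ is the valuation of the resultant of the two invariants of the $\mathfrak p$-component $(g_{\mathfrak p},u_{\mathfrak p})$. Up to a unit, this resultant is the Gram determinant of the basis $g^iu_{\mathfrak p}$. So $\BV_{\mathfrak p}$ is non-split if and only if this length is odd. By \eqref{eq:tau}, passing to an extremal point $\tau_t(P,R)$ does not change the ideal $(P,R)$. Hence for each $(P,R)\in\Sigma$ there is a unit $t$ with $\tau_t(P,R)\in\Sigma$.

Choose $\theta$ in an unramified extension $F'$ of $F$, lifting a root of $\mathfrak p$, such that $P(\theta)\ne0$ for some point of $\Sigma$. Fix a $P$ which maximizes $|P(\theta)|$ on $\Sigma$. Then $|R(\theta)|\le|P(\theta)|$ whenever $(P,R)\in\Sigma$. In other words, $(bu,u)$ is integral at these points, where $b=g(\theta-g)^{-1}\in E_0\otimes_{F_0}F'$. But $b$ is not integral, because $g$ has a unit eigenvalue congruent to $\theta$. One of its coordinates in an $O_{F_0}$-basis of $O_{F'}$ is thus a non-integral $a\in E_0$ with $\tr(a\xi)\in O_{F_0}$ at these points. Lemma \ref{lem:unc}, applied to the part of $D$ over $P$ on which $\BV_{\mathfrak p}$ is non-split, gives a contradiction.
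\end{proof}

\section{Generators of $\CA$}

For a partition $\mu$, let $f_\mu(\Lambda,\Lambda')$ be $1$ if $\Lambda'/\Lambda\cap\Lambda'$ is of type $\mu$, and $0$ otherwise. These are spherical Hecke functions. Put
\[
\Phi_{\mu,\nu}(\Lambda,\Lambda',u)=\sum_{\Lambda''\ni u}f_\mu(\Lambda,\Lambda'')f_\nu(\Lambda'',\Lambda').
\]
This function is supported on $\{\sq\in O_{F_0}\}$. It is fixed by the Fourier transform, and by $\tau_t$ for $t\in O_{F_0}^\times$.

\begin{theorem}\label{thm:gen}
The $\Phi_{\mu,\nu}$ generate $\CA$ under the operators \textup{(a)--(d)}.
\end{theorem}

\subsection{Modules with a vector and a covector}\label{ss:triples}

A \emph{triple} $(A,a,\alpha)$ consists of an $O_F$-module $A$ of finite length, $a\in A$, and $\alpha\in A^\vee=\Hom(A,F/O_F)$. Let $\CF_d$ be the space of functions on isomorphism classes of triples of length $d$, with the inner product $\sum_A|\Aut A|^{-1}\sum_{a,\alpha}h_1\bar h_2$. The Fourier transform on $A\times A^\vee$, with kernel $|A|^{-1}\psi_F(\alpha(a')+\alpha'(a))$, is unitary on $\CF_d$.

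Suppose that $\alpha(a)=0$, and let $c\in O_F$. Put
\[
A_c=\{(x,z)\in A\times F\mid\alpha(x)=z\bmod O_F\}\big/O_F\cdot(ca,1).
\]
With $a_c=(a,0)$ and $\alpha_c(x,z)=z\bmod O_F$, we obtain a triple $\sigma_c(A,a,\alpha)$ of the same length. This defines an action of the additive group $O_F$ on the groupoid of such triples. We let it fix the triples with $\alpha(a)\neq0$. It is unitary on $\CF_d$, and $\alpha\mapsto-\alpha$ conjugates $\sigma_c$ into $\sigma_{-c}$.

For $|\mu|+|\nu|=d$, let $h_{\mu,\nu}(A,a,\alpha)$ be the number of submodules $B$ of type $\mu$ and cotype $\nu$ with $a\in B\subset\ker\alpha$. These submodules, with their types and cotypes, are the same for $A$ and $A_c$. So $h_{\mu,\nu}\circ\sigma_c=h_{\mu,\nu}$. Also $\hat h_{\mu,\nu}=h_{\mu,\nu}$.

\begin{lemma}\label{lem:hall}
Let $h\in\CF_d$, and assume that $h$ and $\hat h$ are supported on $\{\alpha(a)=0\}$.
\begin{enumerate}
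\item[(i)] We have $\hat h=h$, and $h(A,a,\epsilon^2\alpha)=h(A,a,\alpha)$ for $\epsilon\in O_F^\times$.
\item[(ii)] If $h\circ\sigma_c=h$ for some unit $c$, then $h$ is a linear combination of the $h_{\mu,\nu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The partial Fourier transform in $\alpha$ turns $h(A,\cdot)$ into a function on $A\times A$. The two support conditions say that this function is invariant under the upper and lower unipotent subgroups of $\SL_2(O_F)$. Hence it is invariant under $\SL_2(O_F)$. The Weyl element and the diagonal torus give (i).

(ii) We first show that $h\neq0$ implies $h|_{\alpha=0}\ne0$. Let $A=\bigoplus A_i$, with $A_i\simeq O_F/\varpi^{\lambda_i}$ and $\lambda_1\ge\lambda_2\geq\cdots$, be of lexicographically maximal type in the support of $h$. We claim that for each $k$,
\[
h(A,\cdot)=\sum_B\one_{B\times B^\perp}\otimes h_B ,
\]
where $B$ runs through the submodules $\bigoplus_{i<k}B_i$ of $A_{<k}$, and $h_B$ is a function on $A_{\ge k}\times A_{\ge k}^\vee$. This is trivial for $k=1$. Assume it for $k$. The functions $\one_B$ are linearly independent. So each $h_B$ is its own Fourier transform, and is a combination of functions $h(A,(a_{<k},\cdot),(0,\cdot))$.

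Let $(a,\alpha)$ be in the support of $h(A,\cdot)$, with $\alpha_{<k}=0$, and suppose that $\alpha(a_k)\ne0$. Then $A_{<k}$ is a submodule of $A_c$, with quotient $(A_{\geq k})_c$. Let $x$ generate $A_k$ and let $z\in F$ lift $\alpha(x)$. In this quotient,
\[
\varpi^{\lambda_k}(x,z)=-c\varpi^{\lambda_k}z\cdot(a_{\geq k},0)\neq0 .
\]
So the quotient has exponent $>\lambda_k$. The type of an extension dominates the type of the split extension. Hence the type of $A_c$ is lexicographically larger than that of $A$. This is impossible, since $h\circ\sigma_c=h$.

Thus $h_B=\hat h_B$ is supported on $\{\alpha(a_k)=0\}$. As in (i), its partial Fourier transform is invariant under $\SL_2(O_F)$ acting on $A_k\times A_k$. The orbit of a pair in the cyclic module $A_k$ is determined by the submodule which it generates. This proves the claim for $k+1$. For large $k$, the claim shows that $h(A,\cdot,0)\ne0$.

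It remains to see that the $h_{\mu,\nu}|_{\alpha=0}$ span all functions of pairs $(A,a)$. The function $h_{\mu,\nu}$ is supported on types dominated by $\mu+\nu$. On the type $\mu+\nu$, its restriction is $\one_B$ with $B=\bigoplus\varpi^{\nu_i}A_i$, cf.\ \cite[II.4]{Mac}. So the restrictions are linearly independent. On the other hand, elementary automorphisms move any $a$ to an element $(\varpi^{\nu_i})_i$ such that $\nu$ and $\lambda-\nu$ are partitions. So there are at most as many pairs $(A,a)$ as pairs $(\mu,\nu)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}}\label{ss:genproof}

Let $\CC\subset\CA$ be the subspace generated. For a pair $(\Lambda,\Lambda')$, put $M=\Lambda+\Lambda'$, so that $M^\vee=\Lambda\cap\Lambda'$. Let $d(\Lambda,\Lambda')$ be the length of $A=\Lambda'/M^\vee$. Assume inductively that $\CC$ contains all functions supported on $d(\Lambda,\Lambda')<d$.

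To $u=x+x'\in M$, with $x\in\Lambda$ and $x'\in\Lambda'$, we attach the triple $(A,x',(\cdot,u))$. This identifies $M/M^\vee$ with $A\times A^\vee$. Each $h\in\CF_d$ thus gives a function $\Phi_h\in\CA$, supported where $d(\Lambda,\Lambda')=d$ and $u\in M$. We have $\hat\Phi_h=\Phi_{\hat h}$.

\emph{Step 1. It suffices to show that all $\Phi_h$ lie in $\CC$.} Let $K_M$ be the group of $k\in\U(V)$ with $(k-1)M\subset M^\vee$. It fixes $\Lambda$ and $\Lambda'$. Let $u,u'\in M\smallsetminus\varpi M$, with $y=u-u'\in M^\vee$ and $\sq(u)=\sq(u')$. We claim that $u'\in K_Mu$. If $(u,y)$ is a unit, use the quasi-reflection $z\mapsto z-(u,y)^{-1}(z,y)y$. Otherwise, choose $y'\in M^\vee$ such that $(u,y')$ and $(u',y')$ are units, and put $u''=r_{y',1}u\in K_Mu$. Then $(u',u'-u'')$ is a unit, and the first case applies to $u',u''$.

Hence the restriction of $\Phi(\Lambda,\Lambda',\cdot)$ to $M\smallsetminus\varpi M$ depends only on $\sq(u)$ and on $u$ modulo $M^\vee$. By the Cartan decomposition, the stabilizer of $(\Lambda,\Lambda')$ surjects onto $\Aut A$. It follows that the functions supported on $d(\Lambda,\Lambda')=d$ are generated by the $\Phi_h$ under (a) and (b).

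\emph{Step 2. Lowering the distance.} Let $\Omega$ be the set of $(\Lambda,\Lambda',u)$ such that $d(\Lambda,r_{u,t}\Lambda')<d$ for some $t\in F_0^\times$. It is open and stable under dilations. It is also stable under all $\tau_t$, because the closure of $\{r_{u,t}\}_t$ is a group. By compactness and the induction hypothesis, every function supported in $\Omega$ lies in $\CC$.

Let $d(\Lambda,\Lambda')=d$, $u=x+x'\in M$ and $r=r_{u,t}$. Assume that
\[
\epsilon:=\beta-(x',u)=t\delta+\tfrac12\big((x,x')-(x',x)\big)+\tfrac12\big(\sq(x)-\sq(x')\big)
\]
is a unit. This holds for suitable $t\neq0$. Put $\vartheta(y)=y+\epsilon^{-1}(y,u)x'$. Then
\[
r\vartheta(y)=y-\epsilon^{-1}(y,u)x,\qquad\det\vartheta=\beta/\epsilon .
\]
Therefore
\begin{equation}\label{eq:theta}
\vartheta M^\vee\subset r^{-1}\Lambda\cap\Lambda',\qquad d(\Lambda,r\Lambda')\le d+v(\beta).
\end{equation}
If $\alpha(a)=(x',u)$ is non-zero in $F/O_F$, then $v(\beta)<0$. So $(\Lambda,\Lambda',u)\in\Omega$.

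\emph{Step 3. The action of $\tau_1$ outside $\Omega$.} Let $d(\Lambda,\Lambda')=d$, $u\in M$ and $(\Lambda,\Lambda',u)\notin\Omega$. We can choose $u=x+x'$ with $(x',u)=0$. Indeed, after scaling we may assume that $u\notin\varpi M$. Then $(x',u)\in O_F=(M^\vee,u)$ by Step 2, and we modify $x'$ by an element of $M^\vee$. It follows that $\sq(u)\in O_{F_0}$.

Take $t=\pm1$. Then $\epsilon=\beta$ is a unit, and $rx'=x'$. Since we are outside $\Omega$, equality holds in \eqref{eq:theta}. We have $ru=zu$, with $z=-\bar\beta/\beta$ of norm one. The point $(\Lambda,r\Lambda',u)$ is conjugate to $(r^{-1}\Lambda,\Lambda',r^{-1}x+x')$, whose triple is
\[
\big(\Lambda'/\vartheta M^\vee,\ x',\ z(\cdot,u)\big).
\]
The map $y\mapsto(y,(y,u))$ identifies this triple with $(A_c,a_c,z\alpha_c)$, where $c=\beta^{-1}$.

Let $\chi$ be the characteristic function of a coset of $\varpi^dO_{F_0}$ in $O_{F_0}$. On it, $c$ and $z$ are constant modulo $\varpi^d$. Put $h'(A,a,\alpha)=h(A_c,a_c,z\alpha_c)$ if $\alpha(a)=0$, and $h'=h$ otherwise, where $t=1$. We have shown that
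\begin{equation}\label{eq:cong}
\tau_1\big(\chi(\sq)\Phi_h\big)-\chi(\sq)\Phi_{h'}\ \text{ is supported in }\Omega .
\end{equation}

\emph{Step 4. Conclusion.} Let $\CR=\{h\mid\Phi_h\in\CC\}$ and $\CR_\chi=\{h\mid\chi(\sq)\Phi_h\in\CC\}$. By Steps 2 and 3, $\CR=\bigcap_\chi\CR_\chi$, and $\CR$ contains all functions supported on $\{\alpha(a)\ne0\}$. It is stable under the Fourier transform.

It also contains the $h_{\mu,\nu}$. Indeed, let $d(\Lambda,\Lambda')=d$. The lattices $\Lambda''$ with $d(\Lambda,\Lambda'')+d(\Lambda'',\Lambda')=d$ are the preimages of the subgroups $B\times B^\perp$ of $M/M^\vee$. So $\Phi_{\mu,\nu}-\Phi_{h_{\mu,\nu}}$ is supported on $d(\Lambda,\Lambda')<d$.

Now let $h\in\CR_\chi^\perp\subset\CR^\perp$. By \eqref{eq:cong}, the unitary map $h\mapsto h'$ preserves $\CR_\chi$, so $h'\in\CR_\chi^\perp$. Lemma \ref{lem:hall}(i) applies to $h$ and to $h'$. Both $z$ and $-1$ are squares in $O_F^\times$. Hence $h'=h\circ\sigma_c$, and $h$ and $h'$ are invariant under $\alpha\mapsto-\alpha$. This gives $h\circ\sigma_c=h\circ\sigma_{-c}$, that is, $h\circ\sigma_{2c}=h$. By Lemma \ref{lem:hall}(ii) we get $h\in\CR$, so $h=0$. Therefore $\CR=\CF_d$.\qed

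\section{RZ spaces and their intersection numbers}

\subsection{Cycles on $\CN\times\CN$}\label{ss:cycles}

Let $\CN_r$ be the RZ space of signature $(1,r-1)$ and self-dual level, and $\Eb$ the canonical lift of signature $(0,1)$, cf.\ \cite[\S5]{LRZ}. Put $\CN=\CN_m$. Its space of special quasi-homomorphisms is $\BV$. Dimensions and cycles are taken on $\Spec A$, for affine opens $\Spf A$. We use the following facts.

\begin{itemize}
\item For $u\ne0$, the special divisor $\CZ(u)$ is a relative Cartier divisor. For a lattice $L$ of full rank, $\CZ(L)$ is a proper scheme. The special homomorphisms at a $\bar k$-point form a vertex lattice. We have $\dim\CN_\red=m/2-1$. See \cite{KR,VW,LZ}.
\item The period map $\CN^\rig\to\mathbb P^{m-1}$ is \'etale. Its fiber through $X$ is the set of self-dual lattices in the hermitian space $V(X)=\Hom_F(V_p\Eb,V_pX)\simeq V$. The locus where $u$ lifts to a quasi-homomorphism is the preimage of a hyperplane, and there $u$ defines a vector of $V(X)$. See \cite[Ch.~5]{RZ}.
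\item The basic locus of $\Spec A/\varpi$ is $\Spec A\cap\CN_\red$. Indeed, an isoclinic $p$-divisible group over $\bar k[[t]]$ is isogenous to a constant one \cite{OZ}.
\item For the non-basic isogeny classes of signature $(1,m-1)$, the affine Deligne--Lusztig varieties have dimension zero \cite{GHN}.
\end{itemize}

For $u\neq0$, let $\CS_N(u)\subset\CN\times\CN$ be the locus of $(X_1,X_2)$ where $\varpi^Nu$ lifts to $X_1$, and $\varpi^N$ times the quasi-isogeny $X_1\to X_2$ given by the framings lifts.

\begin{lemma}\label{lem:dim}
The generic fiber of $\CS_N(u)$ is smooth of dimension $m-2$. The special fiber has dimension $\le m-2$. Hence a cycle of dimension $m-1$ on $\CS_N(u)$ is the flat closure of its generic fiber.
\end{lemma}

\begin{proof}
The projection to $\CZ(\varpi^Nu)$ is projective, and finite \'etale on the generic fiber. Consider a component of the special fiber. If $X_1$ is basic at its generic point, then so is $X_2$, and the component lies in $\CN_\red\times\CN_\red$. This has dimension $m-2$ because $m$ is even. Otherwise the component is generically finite over its image in the special fiber of $\CZ(\varpi^Nu)$, which has dimension $m-2$.
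\end{proof}

At a point of the generic fiber, the Tate modules are self-dual lattices $\Lambda_1,\Lambda_2$ in $V(X_1)=V(X_2)$. For $\Phi\in\CA$ and $N$ large, let $\CZ(\Phi,u)$ be the cycle of dimension $m-1$ with multiplicity $\Phi(\Lambda_1,\Lambda_2,u)$.

Let $(g,u)\in\U(\BV)\times\BV$ be regular semi-simple, and let $\Gamma_g=\{(x,gx)\}$. Then $\Gamma_g\cap\CS_N(u)$ lies in $\CZ(\varpi^{N'}\langle u,gu,\dots,g^{m-1}u\rangle)$ for large $N'$. So it is a proper scheme. By Lemma \ref{lem:app}, we may define
\[
I_\Phi(g,u)=\langle\Gamma_g,\CZ(\Phi,u)\rangle .
\]
We extend this function on $\CB_1$ by zero. The coefficients of $P$ are bounded on its support. By the definition of the multiplicities, $(1\times r_{u,t})\CZ(\tau_t\Phi,u)=\CZ(\Phi,u)$. The analogous statements for (a) and (b) are clear. This proves the following.

\begin{lemma}\label{lem:abcgeo}
The operators \textup{(a)--(c)} act on $I_\Phi$ as in Lemma \ref{lem:abc}.\qed
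\end{lemma}

\subsection{Arbitrary level on the odd factor}\label{ss:level}

Let $\varphi$ be half-spherical. It is right invariant under a product $U\subset G_0$ of compact open subgroups whose even component is $K$. The member of level $U$ of the RZ tower for $G_0$ is a product $\CN^\rig\times\CM$, on which $G_1$ acts. Its points are pairs $(X^\flat,X)$ up to isogeny, with framings and level structures.

Consider the smooth locus where the quasi-isogeny $X^\flat\times\Eb\to X$ given by the framings lifts. On it, the level structures have a locally constant relative position in $H_0\backslash G_0/U$. So each $\phi\in C_c(H_0\backslash G_0/U)$ defines a cycle $\Delta_\phi$. The cycle attached to $\one_{H_0U}$ is the diagonal cycle. Put
\[
\phi_0=\vol(H_0\cap U)\one_{H_0U},\qquad\phi_1(z)=\int_{H_0}\varphi(hz)\,dh .
\]
For $g\in G_0$ we then have
\begin{equation}\label{eq:orbU}
\Orb(g,\varphi)=\sum_{z\in G_0/U}\phi_1(z)\phi_0(g^{-1}z).
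\end{equation}

\begin{definition}
Let $g\in G_1$ be regular semi-simple. Let $\CZ(g,\varphi)$ be the flat closure in $\CN\times\CN$ of the direct image of the cycle $\Delta_{\phi_1}\times_\CM g\Delta_{\phi_0}$. We define $\Int(g,\varphi)$ to be the intersection number of $\CZ(g,\varphi)$ with the diagonal.
\end{definition}

The proof of the next proposition shows that this makes sense. Since $\Delta_{\phi_0}$ is $H_1$-invariant, it suffices to consider elements $(1,g)$, which we denote by $g$.

When $m=n$ we need coordinates. For $g\in\U(W_i)$, put $\sd=(ge,e)/c_0$. If $\sd\ne1$, there is a unique factorization
\begin{equation}\label{eq:cayley}
g=r_{u-e,t}\,g^\flat,\qquad g^\flat\in\U(W_i^\flat),\quad u\in W_i^\flat,\quad t\in F_0 .
\end{equation}
Here $\beta=c_0/(1-\sd)$. If $g=\left(\begin{smallmatrix}a&b\\c&\sd\end{smallmatrix}\right)$, then $g^\flat=a+bc/(1-\sd)$ and $u=b/(1-\sd)$. All $(g^\flat,u,t)$ with $\beta\ne0$ occur, and $g$ is regular semi-simple if and only if $(g^\flat,u)$ is.

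\begin{proposition}\label{prop:redgeo}
\textup{(i)} Let $m=n+1$. There is $\Phi\in\CA$ such that
\[
\Orb(g,\varphi)=O_\Phi(g^{-1},e),\qquad\Int(g,\varphi)=I_\Phi(g^{-1},e),
\]
for regular semi-simple $g$ in $\U(W_0)$, resp.\ $\U(W_1)$.

\textup{(ii)} Let $m=n$, $\varepsilon=\pm1$ and $\kappa\in C_c^\infty(F\smallsetminus\{1\})$. There is a locally constant, compactly supported family $\Phi_t\in\CA$, $t\in F_0$, such that
\[
\kappa(\sd)\Orb(g,\varphi)=O_{\Phi_t}(g^\flat,u),\qquad\kappa(\sd)\Int(g,\varphi)=I_{\Phi_t}(g^\flat,u),
\]
where $\sd,g^\flat,u,t$ are the coordinates of $\varepsilon g$. Both $\Orb$ and $\Int$ vanish when $|\sd|$ is large.
\end{proposition}

\begin{proof}
Write the elements of $G_0/U$ as $(\Lambda,y)$, with $\Lambda$ a self-dual lattice and $y$ the odd component.

(i) Choose $\Phi$ with $\Phi(\Lambda_1,\Lambda_2,e)=\sum_y\phi_1(\Lambda_1,y)\phi_0(\Lambda_2,y)$. Both cycles are \'etale over $\CM$. Counting lattices gives $\CZ(g,\varphi)=(1\times g)\CZ(\Phi,e)$. This and \eqref{eq:orbU} give the two formulas.

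(ii) Put
\[
\Phi_t(\Lambda_1,\Lambda_2,u)=\kappa(\sd)\sum_y\phi_1(\Lambda_1,y)\,\phi_0(\Lambda_2,\varepsilon r_{u-e,t}^{-1}y),
\]
and $\Phi_t=0$ where $\beta=0$. If $\Lambda_j=h_j\Lambda$, with $\Lambda$ the lattice fixed by $K$, then on the support $h_1^{-1}r_{u-e,t}h_2$ lies in a compact subset of $\{\sd\ne1\}$. So the family has the required support, and $\sd$ is bounded independently of $\kappa$.

The two cycles are transversal over $\CM$, since the period map is \'etale and $e,ge$ are linearly independent. At a point of their fiber product, $g$ lifts to a quasi-isogeny $X_2\times\Eb\to X_1\times\Eb$. Equivalently, $g^\flat\colon X_2\to X_1$ and $u\colon\Eb\to X_1$ lift up to isogeny. Counting lattices gives $\kappa(\sd)\,(1\times g^\flat)\CZ(g,\varphi)=\CZ(\Phi_t,u)$. We conclude as in (i).
\end{proof}

\begin{proposition}\label{prop:models}
Let $\mathfrak M$ be a regular flat formal model of $\CM$ on which the odd factor of $G_1$ acts, with a proper equivariant morphism to an RZ space of parahoric level. Let $\CF_0,\CF_1$ be rational K-classes on $\CN\times\mathfrak M$ whose cycles on the generic fiber are $\Delta_{\phi_0},\Delta_{\phi_1}$. Assume that they are supported on the locus where $\varpi^N$ times the quasi-isogeny $X^\flat\times\Eb\to X$ lifts, for some $N$. Then
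\[
\chi(\CN\times\mathfrak M,\ g\CF_0\Lt\CF_1)=\Int(g,\varphi).
\]
\end{proposition}

\begin{proof}
On the regular formal scheme $\CN\times\mathfrak M\times\CN$, form $p_{12}^*\CF_1\Lt p_{32}^*(g\CF_0)$. Its support is proper over $\CN\times\CN$. Let $\CF$ be its direct image. By the projection formula, the left side is $\chi(\CF\Lt\CO_{\Gamma_1})$. On the support, the quasi-homomorphisms which appear in the preceding proof lift with bounded denominators. So $\CF$ is supported on the same translate of some $\CS_{N'}(e)$, resp.\ $\CS_{N'}(u)$, as $\CZ(g,\varphi)$. By Lemma \ref{lem:dim}, its cycle of dimension $m-1$ is $\CZ(g,\varphi)$. Now apply Lemma \ref{lem:app}.
\end{proof}

\section{Reduction to the semi-Lie version}

\subsection{Statement}

Call $(\Phi,\Psi)\in\CA\times\CA'$ an \emph{AFL pair} if $O_\Phi=O_\Psi$ and $I_\Phi=I_\Psi$.

\begin{theorem}\label{thm:semi}
Every $\Phi\in\CA$ belongs to an AFL pair.
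\end{theorem}

We prove this in \S8. Here we deduce the results of the introduction from it.

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:dict}

Let $e^*$ be the last coordinate function. If $m=n+1$, put
\[
x(\gamma)=\gamma_2^{-1}\gamma_1\cdot(1,e,c_0e^*)\in\CX'.
\]
This maps $G'$ onto $\{\sq=c_0\}$. If $\gamma$ matches $(1,g)$, then $x(\gamma)$ matches $(g^{-1},e)$.

If $m=n$, factor $\varepsilon s_\gamma$ as in \eqref{eq:cayley},
\[
\varepsilon s_\gamma=\big(1-\beta^{-1}(u_1-e)(u_2-c_0e^*)\big)\,s^\flat,\qquad\beta=t\delta+\tfrac12(u_2u_1+c_0),
\]
and put $x(\gamma)=(s^\flat,u_1,u_2)$. Then $\gamma\mapsto(x(\gamma),t)$ maps $\{\sd\neq1\}$ onto the subset $\{\beta\neq0\}$ of $\CX'\times F_0$. If $\gamma$ matches $(1,g)$, then $x(\gamma)$ matches $(g^\flat,u)$, and the values of $t$ agree.

In both cases the fibers are the orbits of $H_1'$ times the odd factor of $H_2'$. Moreover $x(\gamma h)=h^{-1}x(\gamma)$ for $h\in\GL_m(F)$. Since $m$ is even, $\omega(\gamma)=(-1)^{\ell(x(\gamma))}$. Integration along the fibers maps the half-spherical functions onto the $\GL_m(O_F)$-invariant test functions on the image. If $\varphi'$ maps to $\Psi$, resp.\ to a family $\Psi=\Psi_t$, then
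\[
\omega(\gamma)\Orb(\gamma,\varphi')=O_\Psi(x(\gamma)).
\]

Let $\deg$ be $v\circ\det$ of the even component. In the integrand of $\Orb(\gamma,\varphi',s)$ we have
\[
v(\det h_1)=\deg\gamma+\ell(x(\gamma))-\ell(x(\gamma h_2))-\deg(h_1^{-1}\gamma h_2).
\]
Apply Proposition \ref{prop:unique}(i) to $\varphi'$ and to $\deg\cdot\varphi'$. On $G'_{\rs,1}$ only the third term contributes to the derivative, and
\[
-\omega(\gamma)\del(\gamma,\varphi')=2I_\Psi(x(\gamma))\log q .
\]

Now let $m=n+1$. Complete the function $\Phi$ of Proposition \ref{prop:redgeo} to an AFL pair $(\Phi,\Psi)$, and lift $\Psi|_{\sq=c_0}$ to $G'$.

If $m=n$, choose $\kappa_\pm$ with $\kappa_+(\sd)+\kappa_-(-\sd)=1$ on a large compact set. For each sign, complete $\Phi_t$ to a locally constant, compactly supported family of AFL pairs $(\Phi_t,\Psi_t)$. Multiply $\Psi_t$ by the characteristic function of $\{\sd\in\operatorname{supp}\kappa_\pm\}$; this is an operator of type (a). Lift the two families to $G'$ and add.

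In either case we obtain one half-spherical transfer for which the identity of Theorem \ref{thm:main} holds. By Proposition \ref{prop:unique}(ii), it holds for all of them.\qed

\begin{proof}[Proof of Corollary \ref{cor:LRZ}]
By \cite{Les}, the spherical function $\varphi'$ is a transfer of $(\varphi,0)$. On the generic fiber, the atomic correspondences are finite \'etale and act on Tate lattices by the corresponding Hecke functions. So, for any order of composition, $\Delta$ and $\mathbb T_\varphi\Delta$ satisfy the hypotheses of Proposition \ref{prop:models}.
\end{proof}

For a general transfer, one has to project to $\mathscr H_0$ before differentiating.

\begin{corollary}\label{cor:any}
Let $\varphi$ be half-spherical, and let $\varphi'$ be any transfer of $(\varphi,0)$. Write $g_\gamma$ for an element matching $\gamma$. Then for all $\varphi_2'\in C_c^\infty(G'_{\rs,1})$,
\[
2\log q\int_{G'}\omega(\gamma)\Int(g_\gamma,\varphi)\,\overline{\varphi_2'(\gamma)}\,d\gamma=-\frac d{ds}\Big|_{s=0}[\pr\varphi'^\natural,\varphi_2'^\natural]_s .
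\]
\end{corollary}

\begin{proof}
Let $\varphi_0'$ be a half-spherical transfer, and put $\phi=(\varphi'-\varphi_0')^\natural$. Then $[\phi,\phi]_0=0$ by \eqref{eq:unfold}. Since $\mathscr H_0$ and $\mathscr H_0^\perp$ are orthogonal for $[\,,\,]_0$, also $[\pr\phi,\pr\phi]_0=0$. By Proposition \ref{prop:unique}(ii), we may replace $\varphi'$ by $\varphi_0'$.
\end{proof}

\subsection{The fundamental lemma}

The following lemma does not depend on Theorem \ref{thm:semi}. Let $\Psi_0$ be the characteristic function of the integral points of $\CX'$.

\begin{lemma}\label{lem:FL}
Let $f'$ be a spherical function on $\GL_m(F)$ with base change $f_\mu*f_\nu$. Put $\Psi_{\mu,\nu}(x)=\int f'(h)\Psi_0(hx)\,dh$. Then $O_{\Psi_{\mu,\nu}}=O_{\Phi_{\mu,\nu}}$.
\end{lemma}

\begin{proof}
Both test functions are supported on $\{\sq\in O_{F_0}\}$ and fixed by the Fourier transform. We have $O_{\Phi_{\mu,\nu}}(g,u)=\sum_{\Lambda\ni u}(f_\mu*f_\nu)(\Lambda,g\Lambda)$. Where $\sq$ is a unit, the assertion is Leslie's theorem \cite{Les} for $\one\otimes f'$ on $\GL_{m-1}\times\GL_m$, by the dictionary of \S\ref{ss:dict}. So the difference is supported on $\{\sq\in\varpi O_{F_0}\}$. It vanishes over separable $P$, by Proposition \ref{prop:FTan} and Lemma \ref{lem:unc} with $a=\varpi^{-1}$. By continuity it vanishes everywhere.
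\end{proof}

\section{The Fourier transform of intersection numbers}

The aim of this section is the geometric counterpart of Proposition \ref{prop:FTan}.

\begin{theorem}\label{thm:FTgeo}
Over a separable $P$, the map $\Phi\mapsto I_\Phi-\CL O_\Phi$ has values in $\CK_P$ and is equivariant.
\end{theorem}

\subsection{Special divisors at CM points}\label{ss:CM}

Let $k_1/F_0$ be a finite extension such that $E_1=k_1\otimes F$ is a field. Let $\pi$ be a uniformizer of $k_1$, and $Q$ the cardinality of its residue field. For a vector $y$ in a hermitian $E_1$-line, let $\ord y$ be the valuation of its invariant $\xi\in k_1$, as in \S\ref{ss:rankone}.

Suppose that the space of special quasi-homomorphisms of $\CN_r$ is an orthogonal sum $\BV_1\oplus V'$, where $\BV_1$ is a hermitian $E_1$-line. Let $X\in\CN_r(O_C)$ be a point whose period is an eigenline for $E_1$ in $\BV_1\otimes_FC$. It is defined over a finite extension of $\breve F$. All vectors of $V'$ lift up to isogeny, so $V(X)=V_1\oplus V'$. Since $V(X)$ is split, $\ord$ has opposite parities on $V_1$ and $\BV_1$. Let $T\subset V(X)$ be the Tate lattice.

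In this subsection we normalize the valuation of $C$ by $v(\pi)=1$. For $u=u_1+u'$ with $u_1\neq0$, let $i_X(u)$ be the valuation at $X$ of an equation of $\CZ(u)$. Put
\begin{equation}\label{eq:istar}
i_X^*(u)=\frac1{1-Q^{-2}}\int_{V_1}\one_T(y+u')\,\big(Q^{\min(\ord u_1,\,\ord y)}-Q^{-1}\big)^+\,dy .
\end{equation}

\begin{proposition}\label{prop:ineq}
The function $i_X^*-i_X$ is a finite linear combination of characteristic functions of lattices, with non-negative coefficients.
\end{proposition}

\begin{proof}
\emph{Step 1. A one-dimensional group.} Let $\mathfrak l\subset\Lie X[1/p]$ be the line on which $F$ acts through the structure map. By the classification of $p$-divisible groups over $O_C$ \cite[Thm.~B]{SW}, there is a one-dimensional $p$-divisible group $H\to X$ with the same Tate module and with $H^\rig=\log_X^{-1}(\mathfrak l)$. It is isogenous to the product of a Lubin--Tate group $H_1$ for $E_1$ and an \'etale group. Its universal cover has points $\tilde H(O_C)=\tilde H_1(O_C)\times V'$.

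Fix a generator $\mathsf t$ of $T_p\Eb$, and identify $V(X)$ with $V_pX$ by evaluation at $\mathsf t$. Quasi-homomorphisms in characteristic $p$ act on universal covers. By $F$-linearity, the logarithm of $u(\mathsf t)\in\tilde X(O_C)$ lies in $\mathfrak l$. So $u(\mathsf t)$ lies in $\tilde H(O_C)$, and we denote it again by $(u_1,u')$.

For $y\in\tilde H_1(O_C)$, let $\val y=\lim_jQ^{2j}v(y_j)$, where $y_j$ is the coordinate of the image of $\pi^{-j}y$ in $H_1(O_C)$. A generator $y_0$ of the Tate module of $H_1$ has $\val y_0=(1-Q^{-2})^{-1}$. We claim that
\begin{equation}\label{eq:val}
\val y=Q^{\ord y-\ord y_0}\val y_0\qquad\text{for $y\in V_1$ and for $y\in\BV_1$.}
\end{equation}
Let $\mathbf B$ be the Fargues--Fontaine ring for $k_1$, with Frobenius $\sigma$. By \cite[Ch.~4]{FF}, $\tilde H_1(O_C)=\mathbf B^{\sigma^2=\pi}$. Here $y$ corresponds to $\sum_{j\in\mathbb Z}[\tilde y^{Q^{-2j}}]\pi^j$, with $v(\tilde y)=\val y$. The crystalline comparison isomorphism
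\[
\BV_1\otimes_{\mathbb Q_p}B_e\simeq V_1\otimes_{\mathbb Q_p}B_e
\]
respects the hermitian forms. The coordinate of $y$ in the basis $y_0$ is the ratio $y/y_0$. The involution of $E_1\otimes B_e$ acts on such ratios by $\sigma$. Therefore
\[
y\,\sigma(y)\,\xi(y_0)=y_0\,\sigma(y_0)\,\xi(y).
\]
Apply the Gauss valuation $\sum[a_j]\pi^j\mapsto\min_j(v(a_j)+j)$. This gives $\mathsf h(\val y)-\ord y=\mathsf h(\val y_0)-\ord y_0$, where
\[
\mathsf h(a)=\min_j(Q^{-2j}a+j)+\min_j(Q^{1-2j}a+j).
\]
The function $\mathsf h$ is strictly increasing, and $\mathsf h(Qa)=\mathsf h(a)+1$. This proves \eqref{eq:val}.

\emph{Step 2. The valuation in $H$.} For $x\in\tilde H(O_C)$, let $v_H(x)$ be the order of contact of its image in $H$ with the zero section. If $x=(x_1,x')$ with $x_1\notin V_1$, then
\[
v_H(x)=\vol(O_{E_1}y_0)^{-1}\int_{V_1}\one_T(y+x')\val(x_1-y)\,dy .
\]
Indeed, under an isogeny, the order of contact of the image of a point is the sum of the orders of contact of its translates by the kernel. Apply this to the sublattices $\pi^jO_{E_1}y_0\oplus T'$ of $T$, with $T'\subset V'$ small and $j\to\infty$.

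By \eqref{eq:val}, $\val u_1\ne\val y$ for all $y\in V_1$. Also $\vol(O_{E_1}y_0)=Q^{-\ord y_0}$. Hence
\begin{equation}\label{eq:vH}
v_H(u)=\frac1{1-Q^{-2}}\int_{V_1}\one_T(y+u')\,Q^{\min(\ord u_1,\,\ord y)}dy=\sum_{j\in\mathbb Z}a_j\one_{L_j}(u).
\end{equation}
Here we have used $Q^l=\sum_{j\le l}(Q^j-Q^{j-1})$, and
\[
L_j=\{u\mid\ord u_1\ge j,\ \text{and }y+u'\in T\text{ for some }y\in V_1\text{ with }\ord y\geq j\}.
\]
The $a_j$ are positive, and bounded below for $j\ge0$. In the same way, $i_X^*=\sum_{j\ge0}a_j\one_{L_j}$. In either hermitian line, the dual of $\{\ord\ge j\}$ is $\{\ord\ge-1-j\}$. Since $T$ is self-dual, it follows that $L_j^\vee=L_{-1-j}$.

\emph{Step 3. There is a constant $b\geq0$ with $i_X=(v_H-b)^+$.} Let $\mathfrak B$ be the functor of extensions $0\to X\to Y\to\Eb\to0$ of strict $O_{F_0}$-modules with $O_F$-action, over Artinian algebras over the ring of definition of $X$, with a splitting $s$ over $\bar k$. By Grothendieck--Messing theory (see \cite{ACZ} for strict modules), it is unobstructed. Its tangent space is $\Hom_{O_F}(\mathrm{Fil}\,\Eb,\Lie X)$, which has rank one. So, under Baer sum, $\mathfrak B$ is a one-dimensional formal group. The ring $O_F$ acts on its Lie algebra through the structure map.

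The image of $s(\mathsf t)\in\tilde Y$ in $Y$ lies in $X$. This defines an $O_F$-linear homomorphism $\mathfrak B\to X$ over $O_C$. Its logarithm has values in $\mathfrak l$, so it induces $\iota\colon\mathfrak B^\rig\to H^\rig$. If $u$ is a homomorphism over $\bar k$, let $f_u$ be the point $X\times\Eb$ with the splitting $(u,1)$. Then $v(f_u)=i_X(u)$, and $\iota(f_u)$ is the image of $u$.

Conversely, let $u$ be any special quasi-homomorphism, possibly zero, and suppose that $\iota(Y,s)$ is the image of $u$. Then $(s-u)(\mathsf t)$ lies in $T_pY$. The quasi-logarithm of $\mathsf t$ spans the Hodge filtration of $\Eb$, so $s-u$ respects the Hodge filtrations. It therefore lifts to a quasi-homomorphism over $O_C$. This lift is integral on Tate modules, hence is a homomorphism. So $u$ is a homomorphism over $\bar k$, and $(Y,s)=f_u$.

The case $u=0$ shows that $\iota$ is injective. It is thus given by a power series over $O_C$ whose only zero in the open unit disc is a simple zero at the origin. Let $b=v(\iota'(0))$. Then $v(\iota(x))=v(x)+b$, and the image of $\iota$ is $\{v>b\}$. This proves the claim.

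\emph{Step 4.} Suppose that $b<\sum_{j<0}a_j$. Then $i_X>0$ on $L_{-1}$. So $L_{-1}$ consists of homomorphisms over $\bar k$, and is an integral lattice. Since $L_{-1}^\vee=L_0\subset L_{-1}$, it is self-dual. This is impossible in a non-split space. Hence $b\ge\sum_{j<0}a_j$. As the $L_j$ decrease, we get $i_X=\sum_{j\geq0}a_j'\one_{L_j}$, with $0\le a_j'\le a_j$ and $a_j'=a_j$ for large $j$.
\end{proof}

\subsection{Horizontal and vertical parts}\label{ss:hv}

Let $V'$ be a split hermitian space of dimension $r-m\geq0$. Fix self-dual lattices $\Lambda_1,\Lambda_2\subset V$ and $\tilde\Lambda\subset V\oplus V'$. In the generic fiber of $\CN\times\CN\times\CN_r$, consider the points $(X_1,X_2,X)$ such that the quasi-isogenies $X_1\to X_2$ and $X_1\times\Eb^{r-m}\to X$ lift, and the three Tate lattices lie in the $\U(V)$-orbit of $(\Lambda_1,\Lambda_2,\tilde\Lambda)$. Let $\CT$ be the flat closure of this locus. It has dimension $m$, is stable under $\U(\BV)$, and is projective over $\CN$.

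For $y\in V'$, let $\Phi_y(\Lambda,\Lambda',u)$ be the number of members $(\Lambda,\Lambda',\tilde\Lambda')$ of this orbit with $u+y\in\tilde\Lambda'$. For $u\neq0$, the divisor $\CZ(u+y)$ pulls back to a Cartier divisor on $\CT$. By Lemma \ref{lem:dim}, the direct image of its cycle is $\CZ(\Phi_y,u)$. Hence
\begin{equation}\label{eq:chi}
I_{\Phi_y}(g,u)=\chi\big(\CO_\CT\Lt_{\CO_{\CN\times\CN}}\CO_{\Gamma_g}\Lt_{\CO_{\CN_r}}\CO_{\CZ(u+y)}\big).
\end{equation}

Fix $g\in\U(\BV)$ with separable $P$, and let $\CX=\CT\times_{\CN\times\CN}\Gamma_g$. The period of a point of $\CX(O_C)$ is an eigenline of $g$. The eigenlines correspond to the $F$-homomorphisms $E\to C$. An eigenline is admissible if and only if it belongs to an inert factor $E_i$: otherwise the Hodge and Newton degrees differ on the two halves of $E_i$. So the third component $X$ of such a point is as in \S\ref{ss:CM}. Let $e_X$ be the ramification index of the corresponding $k_i$ over $F_0$.

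\begin{lemma}\label{lem:hv}
There is $\zeta\in C_c^\infty(\BV\oplus V')$ with $\hat\zeta=-\zeta$ such that, for all regular semi-simple $(g,u)$ and all $y$,
\begin{align*}
I_{\Phi_y}(g,u)&=\sum_{\CX(O_C)}e_X^{-1}\,i_X(u+y)+\int_{E^1}\zeta(au+y)\,da,\\
\CL O_{\Phi_y}(g,u)&=\sum_{\CX(O_C)}e_X^{-1}\,i^*_X(u+y).
\end{align*}
\end{lemma}

\begin{proof}
There are $[E_i:F]=e_Xf_i$ eigenlines belonging to $E_i$. For each of them, $V(X_1)$ is the hermitian $E$-module obtained from $\BV$ by changing the parity at $i$. The points of $\CX(O_C)$ over it are the members $(\Lambda,g\Lambda,\tilde\Lambda')$ of our orbit. The set $\{\ord=l\}$ has volume $Q^{-l}(1-Q^{-2})$. Comparing \eqref{eq:L} with \eqref{eq:istar} gives the second formula.

On $\CX$, an order of $E$ acts on $X_1$. In characteristic $p$, each field factor of $E$ cuts out an isoclinic summand of the isocrystal, and its slope is locally constant. So $X_1$ is basic on the whole special fiber, and $\CX$ is $\varpi$-adic.

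Modulo $E^1$, only finitely many vertex lattices are stable under a given order of $E$. Choose a torsion-free discrete cocompact subgroup $\Pi\subset E^1$ whose non-trivial elements move each irreducible component of $\CX_\red$ off itself and its neighbours. Then $\Pi\backslash\CX$ is a proper $\varpi$-adic formal scheme with finite generic fiber. It is the union of a closed subscheme killed by a power of $\varpi$ and a finite flat one, hence it is algebraizable.

By Lemma \ref{lem:app}, the class of $\CO_\CT\Lt\CO_{\Gamma_g}$ on $\Pi\backslash\CX$ is a combination of closed points, vertical curves and horizontal curves. We insert this into \eqref{eq:chi}. Closed points contribute zero. The horizontal curves have multiplicity one, because the period map is \'etale and the fixed points of $g$ on $\mathbb P^{m-1}$ are non-degenerate. They contribute the sum over $\CX(O_C)$.

A vertical curve lifts to a proper curve $Y$ in $\CX_\red$, and contributes $\sum_{a\in\Pi}\zeta_Y(au+y)$, where $\zeta_Y(x)=\deg\CO(\CZ(x))|_Y$. By the local modularity theorem of Li--Zhang \cite[Thm.~6.4.9]{LZ}, this function extends to an element of $C_c^\infty(\BV\oplus V')$ with $\hat\zeta_Y=-\zeta_Y$. Averaging over $\Pi\backslash E^1$ gives the first formula.
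\end{proof}

\begin{theorem}\label{thm:CM}
In the situation of \S\ref{ss:CM}, with $r$ even, we have $i_X=i_X^*$.
\end{theorem}

\begin{proof}
Choose $g=(g_1,g')\in E_1^1\times\U(V')$ with separable characteristic polynomial, so close to $1$ that it preserves $T$. Apply Lemma \ref{lem:hv} with $r$ in place of $m$, with no auxiliary space, and with $\Lambda_1=\Lambda_2=\tilde\Lambda$. The test function is then $\Phi_0=\Phi_{\emptyset,\emptyset}$, and $X\in\CX(O_C)$.

The semi-Lie AFL for the unit element \cite[Thm.~1.4, case $t=0$]{ZZha} states that $I_{\Phi_0}=I_{\Psi_0}$. By Lemma \ref{lem:FL} and Proposition \ref{prop:FTan}, the function $\CL O_{\Phi_0}-I_{\Phi_0}$ is therefore fixed by $w$. So is the vertical term in Lemma \ref{lem:hv}. Hence
\[
\sum_{\CX(O_C)}e_X^{-1}(i_X^*-i_X)(u)=\int_{E^1}\zeta'(au)\,da
\]
is fixed by $w$. By Proposition \ref{prop:ineq}, we may take for $\zeta'$ a non-negative combination of characteristic functions of lattices. Then $\hat\zeta'\geq0$ as well. On a non-split space, invariance under $w$ means that $\int_{E^1}(\zeta'+\hat\zeta')(au)\,da=0$. So $\zeta'=0$, and every term of the sum vanishes.
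\end{proof}

\subsection{Proof of Theorem \ref{thm:FTgeo}}

Let $V'$ be the space $V$ with the opposite form. For $N\ge0$, apply \S\ref{ss:hv} to the self-dual lattice
\[
\tilde\Lambda=\{(x,y)\mid x,y\in\varpi^{-N}\Lambda_1,\ x-y\in\varpi^N\Lambda_1\}.
\]
For a function $\phi$ on $\varpi^{-N}\Lambda_1/\varpi^N\Lambda_1$, put $\Phi_\phi=\int\phi(y)\Phi_y\,dy$. Up to a constant, this is the integral of the $\U(V)$-translates of $\one_{(\Lambda_1,\Lambda_2)}\otimes\phi$. So these functions span $\CA$, and $\hat\Phi_\phi=\Phi_{\hat\phi}$. By Lemma \ref{lem:hv} and Theorem \ref{thm:CM},
\[
(I_{\Phi_\phi}-\CL O_{\Phi_\phi})(g,u)=\int_{E^1}\zeta_\phi(au)\,da,\qquad\zeta_\phi(u)=\int_{V'}\zeta(u+y)\phi(y)\,dy .
\]
Since $\hat\zeta=-\zeta$ and $V'$ carries the opposite form, $\zeta_{\hat\phi}=-\hat\zeta_\phi$. This holds for each conjugacy class of $g\in\U(\BV)$ with characteristic polynomial $P$. The theorem follows from the description of $w$ in \S\ref{ss:rankone}.\qed

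\section{Comparison}

\begin{proof}[Proof of Theorem \ref{thm:semi}]
To show that $(\Phi,\Psi)$ is an AFL pair, it suffices to check the two identities over separable $P$. For $O_\Phi=O_\Psi$ this follows from continuity. For the other identity, let $b\in\CB_1$. For large $|t|$ we have $\tau_t\Phi=\Phi$, hence $I_\Phi(\tau_tb)=I_\Phi(b)$. Also $I_\Psi(\tau_tb)=I_\Psi(b)$, by local constancy. By \eqref{eq:tau}, the point $\tau_tb$ lies over a separable polynomial for almost all $t$.

The AFL pairs form a vector space. It is stable under (a)--(c) by Lemmas \ref{lem:abc} and \ref{lem:abcgeo}. It is stable under (d) by Proposition \ref{prop:FTan} and Theorem \ref{thm:FTgeo}. By Theorem \ref{thm:gen}, it remains to show that $(\Phi,\Psi)=(\Phi_{\mu,\nu},\Psi_{\mu,\nu})$ is an AFL pair.

We have $O_\Phi=O_\Psi$ by Lemma \ref{lem:FL}. Put
\[
D=I_\Phi-I_\Psi=(I_\Phi-\CL O_\Phi)-(I_\Psi-\CL O_\Psi),
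\]
where the second expression applies over separable $P$. Both $\Phi$ and $\Psi$ are supported on $\{\sq\in O_{F_0}\}$, and are fixed by the Fourier transform and by $\tau_t$ for units $t$. For $\Psi$ this holds because it holds for $\Psi_0$ and the operators commute with $\GL_m(F)$. By the equivariance statements just used, $D$ satisfies the hypotheses of Proposition \ref{prop:rigid}. So $D$ vanishes over all separable $P$.
\end{proof}

\section{Appendix: Intersections in formal schemes}

We consider formal schemes which are locally formally of finite type over $O_{\breve F}$.

\begin{lemma}\label{lem:app}
Let $\Gamma\subset\CY$ be a regular closed immersion of codimension $r$, and let $\CT\to\CY$ be proper. Assume that $\CX=\CT\times_\CY\Gamma$ is the $\varpi$-adic completion of a proper $O_{\breve F}$-scheme. Let $\CF$ be a coherent sheaf on $\CT$ of dimension $\le a$.

Then the class of $\CF\Lt_{\CO_\CY}\CO_\Gamma$ in $K'(\CX)$ is a combination of structure sheaves of integral subschemes of dimension $\le a-r$. Modulo classes of smaller dimension, it depends only on the $a$-dimensional cycle of $\CF$. In particular, if $a=r$ and $\varpi$ is nilpotent on $\CX$, then $\chi(\CF\Lt\CO_\Gamma)$ depends only on this cycle.

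The same holds on $\Pi\backslash\CX$ if a group $\Pi$ acts on all the data, $\CX\to\Pi\backslash\CX$ is a Zariski covering, and the properness hypothesis holds for $\Pi\backslash\CX$.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the ideal of $\Gamma$, and let $N$ be the pullback of its normal bundle to $\CX$. The graded module $\mathrm{gr}_{\mathcal J}\CF$ is a coherent sheaf on the scheme $N$. The spectral sequence of the $\mathcal J$-adic filtration identifies the class of $\CF\Lt\CO_\Gamma$ with the derived pullback of $\mathrm{gr}_{\mathcal J}\CF$ along the zero section.

The sheaf $\mathrm{gr}_{\mathcal J}\CF$ has dimension $\le a$. Its $a$-dimensional cycle is the specialization of the cycle of $\CF$, cf.\ \cite[\S5.2]{Ful}; this can be checked on affine opens. Every cycle on $N$ is rationally equivalent to the flat pullback of a cycle on $\CX$, cf.\ \cite[Prop.~1.9 and \S20.1]{Ful}. By induction on $a$, every class of dimension $\le a$ on $N$ is thus the pullback of a class of dimension $\le a-r$ on $\CX$. This proves the assertions. All constructions are canonical, so they descend to $\Pi\backslash\CX$.
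\end{proof}

\end{document}
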